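# Critical first-passage percolation on the cubic lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study first-passage percolation on $\mathbb Z^3$ when an edge has weight zero with probability exactly $p_c$. For weights in $\{0,1\}$, we prove that the passage time to distance $R$ has mean and variance of order $\log R$ and satisfies a central limit theorem. For a general critical distribution $F$, the mean and the variance have the orders of $\sum_{k\le \log_2R}a_k$ and $\sum_{k\le \log_2R}a_k^2$, where $a_k=F^{-1}(p_c+2^{-k})$, under optimal moment conditions. Fluctuations are Gaussian when the second series diverges, and infinity is reached in finite time exactly when the first one converges. These results were known in the plane, where they rest on open circuits. We replace circuits by a gluing estimate for first-passage balls, which we derive from the arm estimates of Guo, Li and Zeng.

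**AMS Subject Classification:** *Primary:* 60K35. *Secondary:* 60F05; 82B43.

## 1 Introduction

### 1.1 State of the art

In first-passage percolation, the edges of $\mathbb Z^d$ carry independent nonnegative weights with a common distribution function $F$, and one studies the resulting random distance. See [2] for a survey. Kesten [13] showed that this distance grows linearly if $F(0)<p_c$, where $p_c$ is the bond percolation threshold, and sublinearly otherwise. If $F(0)>p_c$, an infinite cluster of zero-weight edges keeps the distances tight. The remaining case $F(0)=p_c$ is called **critical**.

The critical case is well understood in the plane. For weights in $\{0,1\}$, Chayes, Chayes and Durrett [5] proved that the mean grows logarithmically. Kesten and Zhang [14] obtained a logarithmic variance and a central limit theorem. Zhang [19] found that other critical distributions give bounded passage times, and Damron, Lam and Wang [8] then treated all critical distributions.

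For $d\ge3$, Chayes [6] proved that passage times with weights in $\{0,1\}$ grow more slowly than any power of the distance. To our knowledge, the order of growth, the size and law of the fluctuations, and the criterion for boundedness have all remained open on $\mathbb Z^3$. We settle these questions here.

Critical percolation on $\mathbb Z^3$ has only recently become accessible. The absence of an infinite cluster was proved in 2026 through the reduction of Kozma and Nitzan [15]. Feng [10] then obtained polynomial decay of the one-arm probability, and Guo, Li and Zeng [12] proved its quasi-multiplicativity. The main theorem of [12], recalled as Theorem A below, is the only one of these results that we use.

### 1.2 The model: critical weights on $\mathbb Z^3$

**Weights.** Let $(U_e)$ be independent uniform *labels* in $(0,1)$, indexed by the nearest-neighbour edges of $\mathbb Z^3$. Let $F$ be the distribution function of a law on $[0,\infty)$ with
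$$F(0)=p_c=p_c(\mathbb Z^3).$$
The weight of $e$ is $t_e=F^{-1}(U_e)$, where $F^{-1}(u)=\inf\{t\ge0:F(t)\ge u\}$. An edge is *open* if $U_e\le p_c$, that is, if $t_e=0$. The symbol $\leftrightarrow$ and the word *cluster* refer to open edges. An edge *touches* a set if it has at least one endpoint in that set. We write $Y$ for the minimum of the six weights at the origin.

**Passage times.** For vertex sets $A$ and $D$, let $T(A,D)$ be the infimum of the weights of the paths from $A$ to $D$. Distances and diameters refer to the supremum norm $|\cdot|$. For an integer $R\ge0$, put
$$B(R)=\{x:|x|\le R\},\qquad \partial B(R)=\{x:|x|=R\},\qquad T(R)=T(0,\partial B(R)).$$

**Quantiles.** Recall that $p_c\le1/2$. Set $a_k=F^{-1}(p_c+2^{-k})$ for real $k\ge2$, and $a_k=a_2$ for $0\le k<2$. These numbers are positive, finite and non-increasing in $k$. For $1\le n\le\infty$, define
$$A_n=\sum_{k=1}^n a_k,\qquad V_n=\sum_{k=1}^n a_k^2 .$$
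We write $n(R)=\lfloor\log_2R\rfloor$. Positive constants $c,C$ may depend on $F$ and change from line to line, and $f\asymp g$ means $cg\le f\le Cg$.

### 1.3 The planar theory: Damron, Lam and Wang [8]

**Their results.** On $\mathbb Z^2$, under moment assumptions, the mean and the variance of $T(2^n)$ have the orders of the planar versions of $A_n$ and $V_n$. A central limit theorem holds when the variance diverges. The passage time to infinity is finite if and only if $A_\infty<\infty$.

**Their method.** As in [14], the proofs use nested open circuits around the origin. Every path to infinity meets each circuit, and travel along a circuit is free. The passage time therefore splits exactly into a sum of times between consecutive circuits. This decomposition is not available on $\mathbb Z^3$, where a circuit does not separate space.

### 1.4 Our results: growth and fluctuations

**Theorem 1.** *The following statements hold on $\mathbb Z^3$ whenever $F(0)=p_c$.*

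1. *The limit of $T(R)$ as $R\to\infty$ is a.s. finite if $A_\infty<\infty$, and a.s. infinite otherwise.*
2. *If $\mathbb EY<\infty$, then $\mathbb ET(R)\asymp A_{n(R)}$ for $R\ge2$.*
3. *If $\mathbb EY^2<\infty$, then $\operatorname{Var}T(R)\asymp V_{n(R)}$ for $R\ge2$.*
4. *Assume $\mathbb EY^2<\infty$. If $V_\infty=\infty$, then*
$$\frac{T(R)-\mathbb ET(R)}{\sqrt{\operatorname{Var}T(R)}}\ \Longrightarrow\ \mathcal N(0,1)\qquad\text{as }R\to\infty .$$
*If $V_\infty<\infty$, then $T(R)-\mathbb ET(R)$ converges a.s. and in $L^2$ to a random variable $\xi$.*

Item 1 needs no moment assumption. Those of Items 2 and 3 cannot be weakened, since $T(R)\ge Y$.

For weights in $\{0,1\}$ we have $a_k=1$. The mean and the variance are then both of order $\log R$, and the fluctuations are Gaussian.

If $F(t)=p_c+\exp(-t^{-\gamma})$ for small $t>0$ and the weights are bounded, then $a_k\asymp k^{-1/\gamma}$ and three regimes appear:

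- for $\gamma<1$, the passage times are bounded;
- for $1\le\gamma<2$, they diverge with bounded variance;
- for $\gamma\ge2$, the variance diverges and the central limit theorem holds.

The same description applies between two points.

**Theorem 2.** *Items 2 and 3 and the central limit theorem of Item 4 hold with $T(0,x)$ in place of $T(R)$, where $R=|x|$. If $\mathbb EY^2<\infty$ and $V_\infty<\infty$, then $T(0,x)-\mathbb ET(0,x)$ converges in law, as $|x|\to\infty$, to the sum of two independent copies of $\xi$.*

### 1.5 What replaces the circuits?

The lower bounds in Items 1 and 2 follow quickly from [12]. For everything else, we show that the passage times across adjacent annuli add up, with an error comparable to the cost of a single scale. This requires joining two first-passage balls cheaply.

The difficulty is that exploring such a ball reveals that its boundary edges are expensive. They cannot be used afterwards for a sprinkling argument. We therefore grow a third set, starting from a large open cluster and admitting slightly larger labels at each round. We then condition in two ways. Given the ball, the growing set soon has many edges of contact with it. Given the growing set, these same edges still have a fresh chance of being cheap.

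Several ingredients come from earlier work. Raising the threshold on boundary edges in rounds goes back to Grimmett and Marstrand [11]. Second moments over marked vertices of a path are used in [10, 12]. Our contact estimate combines a ghost field, as in Aizenman and Barsky [1], with an exit decomposition of the kind used by Duminil-Copin and Tassion [9]. The dyadic splitting in Section 3 follows Le Gall's treatment of the range of a random walk [16], and the variance lower bound follows the scheme of [17, 18].

Section 2 states the gluing estimate (Proposition 1) and proves Items 1 and 2. Section 3 proves Items 3 and 4, and Section 4 proves Theorem 2. Proposition 1 is proved in Section 5. Section 6 discusses the scope of the results.

## 2 Proof of Theorem 1, Items 1–2

### 2.1 Critical estimates

Let $\pi(R)=\mathbb P(0\leftrightarrow\partial B(R))$, so that $\pi(0)=1$, and let $W(r,R)=\mathbb P(B(r)\leftrightarrow\partial B(R))$.

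**Theorem A** (Guo, Li and Zeng [12, Theorem 1.1]). *There are constants $0<\kappa\le\alpha<1$ such that, for all integers $1\le r\le R$,*
$$c\Big(\frac rR\Big)^{\alpha}\le\frac{\pi(R)}{\pi(r)}\asymp W(r,R)\le C\Big(\frac rR\Big)^{\kappa}. \tag{1}$$
*Moreover, there is an integer $L_0$ such that, for all $x\ne0$,*
$$\mathbb P\big(0\leftrightarrow x\text{ in }B(L_0|x|)\big)\ge c\,\pi(|x|)^2 . \tag{2}$$

The paper [12] is a recent preprint. Its proof uses an annulus estimate from a companion paper, which it lists as in preparation. We take Theorem A as given.

We also use an observation of Cox and Durrett [7]. Two distinct vertices $x,y$ are joined by six edge-disjoint paths, say of length at most $\ell$. Hence
$$\mathbb P(T(x,y)>t)\le\big(\ell\,\mathbb P(t_e>t/\ell)\big)^6=\ell^6\,\mathbb P(Y>t/\ell),$$
and for $q>0$,
$$\mathbb EY^q<\infty\quad\Longrightarrow\quad\mathbb E\,T(x,y)^q<\infty . \tag{3}$$

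### 2.2 Gluing

**Definition 1.** Let $r\ge1$ be an integer. A random finite set $K\subset\mathbb Z^3$ is *$r$-admissible* if:

- (a) it always contains a path of diameter at least $r$ lying in $B(10r)$;
- (b) for each finite $K_0$, the event $\{K=K_0\}$ is determined by the labels of the edges touching $K_0$;
- (c) for each finite $Z$, there is a random set $K^Z$, determined by the labels of the edges not touching $Z$, such that $K=K^Z$ whenever $K\cap Z=\emptyset$.

Deterministic sets satisfy (b) and (c). So do first-passage balls.

**Lemma 1.** *Let $H$ be a finite box, let $A,D\subset H$ be nonempty, and let $T_H$ be the passage time over paths in $H$. The set*
$$K(H,A,D)=\{v\in H:T_H(A,v)\le T_H(A,D)\}$$
*satisfies (b) and (c). It contains every minimizing path from $A$ to $D$ in $H$.*

*Proof.* Write $K$ for this set and $t^*=T_H(A,D)$. A path in $H$ starting from $A$ with weight at most $t^*$ stays in $K$. A path that leaves $K$ has weight greater than $t^*$ as soon as it has crossed its first exit edge.

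Change the labels of edges not touching $K$. Both statements still hold for the old set $K$ and the old value $t^*$. The paths from $A$ of weight at most $t^*$ are thus unchanged, and so are their weights. Hence $t^*$ and $K$ are unchanged, which gives (b).

Deleting a set $Z$ disjoint from $K$ also leaves these paths unchanged. So (c) holds with $K^Z$ defined by the same formula in $H\setminus Z$, with $\inf\emptyset=\infty$. ∎

Our main tool is the next estimate, proved in Section 5. It does not require the two sets to be independent.

**Proposition 1.** *There are $\delta\in(0,1)$ and $r_0$, with $r_0^{-\delta}\le1/4$, for which the following holds. Let $r\ge r_0$, let $K_1,K_2$ be $r$-admissible, and put $w_r=F^{-1}(p_c+r^{-\delta})$. For every integer $1\le j\le r^\delta$,*
$$\mathbb P\big(T(K_1,K_2)>2j\,w_r\big)\le C\exp(-cj^{1/5}). \tag{4}$$
*If $\mathbb EY<\infty$, then also*
$$\|T(K_1,K_2)\|_4\le C\,(w_r+r^{-1}). \tag{5}$$

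### 2.3 Passage times across annuli

Put $R_0=0$ and $R_k=2^k$ for $k\ge1$. Let $S_k=\partial B(R_k)$. For $0\le l<k<n$, define
$$T_{l,n}=T(S_l,S_n),\qquad T_n=T_{0,n},\qquad D_{l,k,n}=T_{l,n}-T_{l,k}-T_{k,n}.$$
Every path from $S_l$ to $S_n$ meets $S_k$, so $D_{l,k,n}\ge0$.

Such a path can be stopped at its first visit to $S_n$ and started from its last earlier visit to $S_l$. Thus $T_{l,n}$ depends only on the edges of $B(R_n)$ that are not edges of $B(R_l)$. In particular, variables attached to non-overlapping intervals of scales are independent.

Fix $k_0\ge2$ with $2^{k_0-1}\ge r_0$, and consider the non-increasing sequence
$$b_k=a_{\delta(k-1)}+2^{-k},\qquad k\ge1 .$$

**Lemma 2.** *Let $k\ge k_0$ and $0\le l<k<n$. If $X$ is either $T_{k,k+1}$ or $D_{l,k,n}$, then $\mathbb E[X\wedge1]\le Cb_k$. If $\mathbb EY<\infty$, then $\|X\|_4\le Cb_k$.*

*Proof.* Take $r=2^{k-1}$, so that $w_r=a_{\delta(k-1)}$. We show that $X\le T(K_1,K_2)$ for two $r$-admissible sets. For $T_{k,k+1}$, take $S_k$ and $S_{k+1}$.

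For $D_{l,k,n}$, take $H=B(R_n)$, $K_1=K(H,S_l,S_k)$ and $K_2=K(H,S_n,S_k)$. The set $K_1$ contains a path from $S_{k-1}$ to $S_k$ in $B(2r)$, and $K_2$ contains a path from $S_k$ to $S_{k+1}$ in $B(4r)$. By Lemma 1, both sets are admissible. Every vertex of $K_1$ is within time $T_{l,k}$ of $S_l$, and every vertex of $K_2$ is within time $T_{k,n}$ of $S_n$. Therefore $D_{l,k,n}\le T(K_1,K_2)$.

The second claim now follows from (5). For the first, let $J=\lfloor r^\delta\rfloor$. By (4),
$$\mathbb E[X\wedge1]\le\mathbb E[X\wedge2Jw_r]+\mathbb P(X>2Jw_r)\le Cw_r+C/r. \qquad ∎$$

The next lemma provides barriers of any fixed thickness.

**Lemma 3.** *For every integer $N\ge1$, there are $c_N>0$ and $k_N\ge k_0$ such that*
$$\mathbb P(T_{k,k+1}\ge Na_{4k})\ge c_N\qquad\text{for all }k\ge k_N.$$

*Proof.* By (1), there is an integer $M\ge2$ with $W(u,Mu)\le1/2$ for all $u\ge1$. For large $k$, take $u=\lfloor2^k/(3M(N+1))\rfloor$. Cover $B(2^{k+1})$ by at most $C_N$ boxes $x+B(u)$, where $C_N$ does not depend on $k$. By the Harris–FKG inequality, with probability at least $2^{-C_N}$ none of these boxes is connected to the corresponding set $x+\partial B(Mu)$.

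On this event, every cluster meeting $B(2^{k+1})$ has diameter at most $2Mu$. If a path from $S_k$ to $S_{k+1}$ in $B(2^{k+1})$ has $\nu$ closed edges, then $2^k\le3Mu(\nu+1)$, so $\nu\ge N$.

Except with probability $C2^{-k}$, no edge of $B(2^{k+1})$ has its label in $(p_c,p_c+2^{-4k}]$. Each closed edge of this box then has weight at least $a_{4k}$. ∎

Finally, for $q\in\{1,2\}$ and $n\ge1$,
$$\sum_{k=1}^nb_k^q\le C\sum_{k=1}^na_k^q,\qquad\qquad\sum_{k=1}^na_{4k}^q\ge\frac14\sum_{k=1}^na_k^q-a_1^q. \tag{6}$$
The first bound holds because each integer equals $\lfloor\delta(k-1)\rfloor$ for at most $1+1/\delta$ values of $k$, and because $a_0=a_1>0$. The second follows from $4a_{4k}^q\ge a_{4k}^q+\dots+a_{4k+3}^q$.

### 2.4 Proof of Item 1

We have
$$T_{k+1}-T_k=T_{k,k+1}+D_{0,k,k+1}. \tag{7}$$
If $A_\infty<\infty$, Lemma 2 and (6) give $\sum_k\mathbb E[(T_{k+1}-T_k)\wedge1]<\infty$. The nonnegative increments (7) are then a.s. summable. Since $T(R)$ is non-decreasing, it has a finite limit.

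If $A_\infty=\infty$, consider the variables $a_{4k}\mathbf 1\{T_{k,k+1}\ge a_{4k}\}$. They are independent, nonnegative and uniformly bounded. Their means have an infinite sum by Lemma 3 and (6), so their sum is a.s. infinite. As $T_n\ge\sum_{k<n}T_{k,k+1}$, we get $T_n\to\infty$ a.s. ∎

### 2.5 Proof of Item 2

By (3), $\mathbb ET_{k_0}<\infty$. Summing (7) and using Lemma 2 and (6), we get $\mathbb ET_n\le CA_n$.

Lemma 3 with $N=1$ and (6) give $\mathbb ET_n\ge cA_n-C$. Also $\mathbb ET_n\ge\mathbb EY>0$. Together these two bounds imply $\mathbb ET_n\ge c'A_n$.

For $n=n(R)$, we conclude from $T_n\le T(R)\le T_{n+1}$ and $A_{n+1}\le2A_n$. ∎

## 3 Proof of Theorem 1, Items 3–4

In this section we assume $\mathbb EY^2<\infty$. We write
$$\overline X=X-\mathbb EX,\qquad\qquad\beta_{m,n}^2=\sum_{k=m}^{n-1}b_k^2 .$$
By (7) and Lemma 2,
$$\|T(R)-T_n\|_4\le\|T_{n+1}-T_n\|_4\le Cb_n\qquad\text{for }n=n(R)\ge k_0. \tag{8}$$
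Since $T_n=T_{k_0}+D_{0,k_0,n}+T_{k_0,n}$, Lemma 2 and (3) also give
$$\|T(R)-T_{k_0,n}\|_2\le C\qquad\text{for }n=n(R)>k_0. \tag{9}$$

### 3.1 Approximation by independent sums

Let $k_0\le m<n$ and $i\ge0$. Cut $[m,n]$ at the points of $m+2^i\mathbb Z$, and let $\Sigma_i$ be the sum of $T_{l,l'}$ over the resulting intervals $[l,l']$. Its terms are independent, and $\Sigma_i=T_{m,n}$ for large $i$.

**Lemma 4.** *Uniformly in $k_0\le m<n$ and $I\ge0$,*
$$\|\overline T_{m,n}-\overline\Sigma_I\|_4\le C\,2^{-I/2}\beta_{m,n}\qquad\text{and}\qquad\|\overline T_{m,n}\|_4\le C\beta_{m,n}.$$

*Proof.* For independent centred variables, expanding the fourth power gives
$$\Big\|\sum X_k\Big\|_4^2\le\sqrt3\,\sum\|X_k\|_4^2. \tag{10}$$
Let $Q_i$ be the set of $k\in(m,n)$ for which $k-m$ is an odd multiple of $2^i$. Then
$$\Sigma_{i+1}-\Sigma_i=\sum_{k\in Q_i}D_{k-2^i,\;k,\;(k+2^i)\wedge n},$$
and the terms of this sum are independent. For $k\in Q_i$, monotonicity gives $b_k^2\le2^{-i}\beta^2_{k-2^i,k}$. By Lemma 2 and (10),
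$$\|\overline\Sigma_{i+1}-\overline\Sigma_i\|_4^2\le C\sum_{k\in Q_i}b_k^2\le C\,2^{-i}\beta_{m,n}^2 .$$
Summing the norms over $i\ge I$ proves the first bound. The second follows from the case $I=0$, since Lemma 2 and (10) give $\|\overline\Sigma_0\|_4\le C\beta_{m,n}$. ∎

### 3.2 Proof of Item 3

The upper bound follows from (9), Lemma 4 and (6). For $n(R)\le k_0$ it follows from (3). We obtain the lower bound from two separate contributions.

**The edges at the origin.** Let $T^*$ be the smallest weight of a path that avoids $0$ and joins a neighbour of $0$ to $\partial B(R)$. It is independent of the six edges at $0$. If these edges are all open, then $T(R)=T^*$. If their labels all exceed $p_c+1/4$, then $T(R)\ge T^*+a_2$. The conditional means of $T(R)$ on these two events differ by at least $a_2$, and both events have a fixed positive probability. Hence
$$\operatorname{Var}T(R)\ge c. \tag{11}$$

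**The barriers.** Let $N$ be an integer, to be chosen below. For $k_N\le k\le n-2$, put $\mathcal W_k=\{T_{k,k+1}\ge Na_{4k}\}$ and write
$$T_n=(T_k+T_{k+1,n})+(T_{k,k+1}+D_{0,k,n}+D_{k,k+1,n}).$$
The first bracket is independent of $\mathcal W_k$. The second is at least $Na_{4k}$ on $\mathcal W_k$. By Lemma 2 its mean is at most $C_1b_k$, where $C_1$ does not depend on $N$. Therefore
$$\operatorname{Cov}(T_n,\mathbf 1_{\mathcal W_k})\ge\mathbb P(\mathcal W_k)\,(Na_{4k}-C_1b_k).$$
The events $\mathcal W_k$ are independent, so Bessel's inequality and Lemma 3 give
$$\operatorname{Var}T_n\ \ge\ \sum_{k=k_N}^{n-2}\operatorname{Cov}(T_n,\mathbf 1_{\mathcal W_k})^2\ \ge\ c_N^2\sum_{k=k_N}^{n-2}(Na_{4k}-C_1b_k)_+^2 .$$
For $x,y\ge0$ we have $(x-y)_+^2\ge x^2/2-y^2$. By (6), the last sum is thus at least
$$\frac{N^2}2\Big(\frac{V_n}4-(k_N+2)a_1^2\Big)-C_2V_n,$$
where $C_2$ does not depend on $N$. Fix $N$ with $N^2/8\ge C_2+1$. Then $\operatorname{Var}T_n\ge cV_n-C$.

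By (8), a bound of the same form holds for $\operatorname{Var}T(R)$ with $n=n(R)$. Together with (11), it yields $\operatorname{Var}T(R)\ge c'V_{n(R)}$. ∎

### 3.3 Proof of Item 4

**The case $V_\infty=\infty$.** Let $n=n(R)$ be large. Take $m=k_0$, and define $I$ by $2^I\le\sqrt{V_n}<2^{I+1}$. By (9), Lemma 4 and (6),
$$\|\overline{T(R)}-\overline\Sigma_I\|_2\le C+CV_n^{1/4}=o(\sqrt{V_n}). \tag{12}$$
Item 3 then gives $\operatorname{Var}\Sigma_I\sim\operatorname{Var}T(R)\asymp V_n$.

Each interval $[l,l']$ used in $\Sigma_I$ satisfies $\beta_{l,l'}^2\le2^Ib_1^2$. By Lemma 4,
$$\sum_{[l,l']}\mathbb E\,\overline T_{l,l'}^{\,4}\ \le\ C\sum_{[l,l']}\beta_{l,l'}^4\ \le\ C\,2^IV_n=o(V_n^2).$$
Lyapunov's central limit theorem therefore applies to $\Sigma_I$, and (12) transfers it to $T(R)$.

**The case $V_\infty<\infty$.** For $k_0\le m<n$, we have $T_n-T_m=T_{m,n}+D_{0,m,n}$. Lemmas 2 and 4 give
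$$\mathbb E\,|\overline T_n-\overline T_m|^4\le C\Big(\sum_{k=m}^{n-1}b_k^2\Big)^2.$$
Since $\sum b_k^2<\infty$, the sequence $\overline T_n$ converges in $L^2$. By the maximal inequality [3, Theorem 10.2], this bound for all pairs of indices implies
$$\mathbb P\Big(\sup_{n>m}|\overline T_n-\overline T_m|>t\Big)\le Ct^{-4}\Big(\sum_{k\ge m}b_k^2\Big)^2,\qquad t>0.$$
So the convergence is also almost sure. Finally, by (8), $T_{n+1}-T_n$ tends to $0$ a.s. and in $L^4$. This extends both convergences to all radii. ∎

## 4 Passage times between two points

*Proof of Theorem 2.* Let $n=n(|x|)\ge k_0+1$ and $r=2^{n-2}$. The boxes $B(r)$ and $x+B(r)$ are disjoint and lie in $B(10r)$. The variable $T'_{n-2}=T(x,x+\partial B(r))$ is an independent copy of $T_{n-2}$. By Lemma 1, the sets
$$K_1=K\big(B(r),\{0\},\partial B(r)\big),\qquad K_2=K\big(x+B(r),\{x\},x+\partial B(r)\big)$$
are $r$-admissible. A path from $0$ to $x$ must leave the first box before its last entrance to the second. Hence
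$$0\le T(0,x)-T_{n-2}-T'_{n-2}\le T(K_1,K_2).$$
If $\mathbb EY<\infty$, (5) gives
$$\|T(0,x)-T_{n-2}-T'_{n-2}\|_4\le Cb_{n-1}. \tag{13}$$

The estimate of the mean and the upper bound on the variance follow from Theorem 1. So does the bound $\operatorname{Var}T(0,x)\ge cV_n-C$. The proof of (11) applies with $\{x\}$ in place of $\partial B(R)$, which completes the lower bound. The finitely many remaining values of $x$ are covered by (3) and the same argument.

If $V_\infty=\infty$, the error in (13) is $o(\sqrt{V_n})$. If $V_\infty<\infty$, it tends to $0$. Both limit theorems thus follow from Item 4. ∎

## 5 Proof of Proposition 1

Throughout this section, $r$ is a large integer and
$$\delta=\frac{\kappa(1-\alpha)}{40},\qquad\varepsilon=r^{-2\delta},\qquad\Lambda=B\big((10+20L_0)r\big).$$
A *contact* between two disjoint sets is an edge of $\Lambda$ with one endpoint in each. By (2),
$$\mathbb P(x\leftrightarrow y\text{ in }\Lambda)\ge c\,\pi(20r)^2\qquad\text{for all }x,y\in B(10r). \tag{14}$$

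### 5.1 A second moment bound

**Lemma 5.** *Let $u\ge1$, and let $x_1,\dots,x_u$ be vertices with $|i-j|\le|x_i-x_j|\le2u$. Select each $x_i$ independently with probability $h\in[u^{\alpha-1},1]$. Let $N$ count the selected $x_i$ such that $x_i\leftrightarrow x_i+\partial B(u)$. Then $\mathbb EN=hu\pi(u)$ and $\mathbb EN^2\le C(\mathbb EN)^2$.*

*Proof.* Fix $i\ne j$ and put $d=|x_i-x_j|$. If both vertices have an arm of length $u$, they have arms in the two disjoint boxes of radius $\lfloor d/3\rfloor$ around them. If moreover $2d\le u$, there is also a crossing from $x_i+\partial B(2d)$ to $x_i+\partial B(u)$ that uses no edge of these boxes.

The probability of the two arms is therefore at most $\pi(\lfloor d/3\rfloor)^2\,W(2d,u)$ if $2d\le u$, and at most $\pi(\lfloor d/3\rfloor)^2$ otherwise. By (1), in both cases it is at most
$$C\pi(d)\pi(u)\le C\Big(\frac u{|i-j|}\Big)^{\alpha}\pi(u)^2 .$$
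Since $\alpha<1$, summing over $i$ and $j$ gives $\mathbb EN^2\le hu\pi(u)+C(hu\pi(u))^2$. Finally, $hu\pi(u)\ge u^\alpha\pi(u)\ge c$ by (1). ∎

### 5.2 Creating many contacts

Let $K$ and $Z$ be disjoint deterministic subsets of $\Lambda$. Under $\mathbb P_\varepsilon$, the edges of $\Lambda$ are independent. Those touching $Z$ are open with probability $\varepsilon$, and the others with probability $p_c$. Let $Z^+$ be the set of vertices connected to $Z$ in $\Lambda\setminus K$, including $Z$ itself.

**Lemma 6.** *There is $c_0>0$ such that the following holds for all large $r$. Let $1\le\lambda\le r^{\delta/4}$ and $s=\lfloor r/\lambda\rfloor$. If each of $K$ and $Z$ contains a path of diameter at least $s$ lying in $B(10r)$, then*
$$\mathbb P_\varepsilon\big(Z^+\text{ has at least }r^{3\delta}\text{ contacts with }K\big)\ge c_0\lambda^{-4}.$$

*Proof.* We connect two sparse random subsets of $K$ and $Z$. A given vertex is unlikely to reach either subset, and this forces many contacts.

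**Two sparse sets.** Put $u=\lfloor s/10\rfloor$, so that $u\ge r^{1/2}$ and $u\ge cr/\lambda$. Choose a vertex $x$ on the path in $K$ and a vertex $y$ on the path in $Z$ with $|x-y|\ge s/2$. Each path reaches distance at least $s/2$ from any of its own vertices. We can thus choose $x_i\in K\cap B(10r)$ and $y_i\in Z\cap B(10r)$ with
$$|x_i-x|=|y_i-y|=i,\qquad1\le i\le u.$$
Select each of these $2u$ vertices independently with probability $h=u^{\alpha-1}$. Call the selected sets $G_K\subset K$ and $G_Z\subset Z$. All probabilities below include this selection.

For any vertex $v$ and $G\in\{G_K,G_Z\}$, taking $\ell=\lceil h^{-1/4}\rceil$ and using (1), we get
$$\mathbb P(v\leftrightarrow G)\le h(2\ell+1)^3+\pi(\ell)\le Ch^{\kappa/4}\le Cr^{-5\delta}=:\eta. \tag{15}$$

Let $N$ count the pairs in $G_K\times G_Z$ that are connected in $\Lambda$. By (14) and (1),
$$\mathbb EN\ge c\,h^2u^2\pi(20r)^2\ge c\lambda^{-2}(hu\pi(u))^2 .$$
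We have $N\le N_KN_Z$, where $N_K$ and $N_Z$ are the counts of Lemma 5 for the two families. These counts are independent, because the boxes $x+B(2u)$ and $y+B(2u)$ are disjoint. So $\mathbb EN^2\le C(hu\pi(u))^4$, and the Cauchy–Schwarz inequality gives
$$\mathbb P(G_K\leftrightarrow G_Z\text{ in }\Lambda)\ge c_1\lambda^{-4}. \tag{16}$$

**Contacts with $Z$.** Let $\mathcal C$ be the set of vertices connected to $G_K$ in $\Lambda\setminus Z$, and let $X$ be its number of contacts with $Z$. Consider an open path from $G_K$ to $G_Z$ in $\Lambda$. Its last exit from $\mathcal C$ uses one of these contacts, and the rest of the path avoids $\mathcal C$.

Given $G_K$ and $\mathcal C$, the set $G_Z$ and the edges not touching $\mathcal C$ keep their original law. By (15), the conditional probability of the event in (16) is at most $\eta X$. Consequently,
$$\mathbb P(X\ge1/\varepsilon)\ge c_1\lambda^{-4}-\eta/\varepsilon .$$
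The pair $(G_K,\mathcal C)$ has the same law under $\mathbb P_\varepsilon$. Given this pair, each contact is then open with probability $\varepsilon$, independently. As $1-e^{-1}\ge1/2$,
$$\mathbb P_\varepsilon(Z\leftrightarrow G_K)\ge\tfrac12\big(c_1\lambda^{-4}-\eta/\varepsilon\big). \tag{17}$$

**Contacts with $K$.** Let $X^+$ be the number of contacts between $Z^+$ and $K$. The last exit from $Z^+$ of an open path from $Z$ to $G_K$ uses one of these contacts. Given $Z^+$, the edges not touching $Z^+$ are independent and open with probability $p_c$, and $G_K$ keeps its law. So (15) gives $\mathbb P_\varepsilon(Z\leftrightarrow G_K\mid Z^+)\le\eta X^+$. With (17), we obtain
$$\mathbb P_\varepsilon(X^+\ge r^{3\delta})\ge\tfrac12\big(c_1\lambda^{-4}-\eta/\varepsilon\big)-\eta r^{3\delta}\ge\tfrac12c_1\lambda^{-4}-Cr^{-2\delta}.$$
Since $\lambda^{-4}\ge r^{-\delta}$, the lemma holds with $c_0=c_1/4$. ∎

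### 5.3 Reaching an admissible set

**The growth process.** Put $p_i=p_c+i\varepsilon$ for $0\le i\le r^\delta$. Given $z\in\Lambda$, let $Z_0$ be the cluster of $z$ in $\Lambda$. To form $Z_i$, consider the edges of $\Lambda$ that leave $Z_{i-1}$ and have label at most $p_i$. Add to $Z_{i-1}$ the clusters in $\Lambda$ of their outer endpoints.

Each vertex of $Z_i$ is joined to $z$ by a path with at most $i$ closed edges, all with label at most $p_c+r^{-\delta}$. Thus
$$T(z,v)\le i\,w_r\qquad\text{for all }v\in Z_i. \tag{18}$$

Fix a possible history $\zeta_0\subset\dots\subset\zeta_i$, and put $\zeta_{-1}=\emptyset$. The event $\{Z_0=\zeta_0,\dots,Z_i=\zeta_i\}$ is the intersection of three conditions:

- the process run inside $\zeta_i$ has this history;
- the edges from $\zeta_{i-1}$ to $\Lambda\setminus\zeta_i$ have labels greater than $p_i$;
- the edges from $\zeta_i\setminus\zeta_{i-1}$ to $\Lambda\setminus\zeta_i$ have labels greater than $p_c$.

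The first condition involves only edges with both endpoints in $\zeta_i$. We obtain the following Markov property.

> **(M)** Given $Z_0,\dots,Z_i$, the labels of the edges of $\Lambda$ leaving $Z_i$ and of all edges not touching $Z_i$ are independent. Each of the former is at most $p_{i+1}$ with probability at least $\varepsilon$. The latter are uniform.

The same holds for the process run in any fixed subset of $\Lambda$.

From now on, fix an integer $2\le j\le r^\delta$, and put
$$\lambda=\lfloor j^{1/5}\rfloor,\qquad s=\lfloor r/\lambda\rfloor .$$
Call a vertex $z\in B(4r)$ *long* if $z\leftrightarrow z+\partial B(s)$. This event has probability $\pi(s)$ and is determined by $Z_0$.

**Lemma 7.** *If $K$ is $r$-admissible and $z\in B(4r)$, then*
$$\mathbb P(z\text{ is long},\ Z_j\cap K=\emptyset)\le2\pi(s)e^{-c\lambda}.$$

*Proof.* Split the event into $E_1$ and $E_2$, according to whether $Z_{j-1}$ has fewer than $r^{3\delta}$ contacts with $K$ or at least that many.

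**Few contacts: we condition on $K$.** Fix a possible value $K_0$ of $K$ with $z\notin K_0$. Let $(Z_i')$ be the growth process from $z$ in $\Lambda\setminus K_0$. By (b), it is independent of $\{K=K_0\}$. On $E_1\cap\{K=K_0\}$, we have $Z_i'=Z_i$ for all $i\le j$.

The probability that $Z_0'$ reaches distance $s$ from $z$ is at most $\pi(s)$. When it does, every $Z'_i$ contains a path of diameter at least $s$ in $B(10r)$, and so does $K_0$ by (a). By (M), given the history up to step $i$, the set $Z'_{i+1}$ stochastically dominates the set $Z^+$ built from $Z=Z_i'$ and $K_0\cap\Lambda$. By Lemma 6, it has at least $r^{3\delta}$ contacts with $K_0$ with conditional probability at least $c_0\lambda^{-4}$.

The number of contacts is non-decreasing in $i$. Summing over $K_0$, we get
$$\mathbb P(E_1)\le\pi(s)\,(1-c_0\lambda^{-4})^{j-1}\le\pi(s)\,e^{-c_0\lambda/2},$$
because $j-1\ge\lambda^5/2$.

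**Many contacts: we condition on the growth.** Fix a history up to step $j-1$ in which $z$ is long, and let $\zeta$ be the value of $Z_{j-1}$. Condition also on the labels of the edges not touching $\zeta$. These determine the set $K^\zeta$ of (c).

On $E_2$ we have $K=K^\zeta$. So $K^\zeta$ is disjoint from $\zeta$ and has at least $r^{3\delta}$ contacts with it. All these contacts have labels greater than $p_j$, since otherwise $Z_j$ would meet $K$. By (M),
$$\mathbb P(E_2)\le\pi(s)\,(1-\varepsilon)^{r^{3\delta}}\le\pi(s)\,e^{-r^\delta}\le\pi(s)\,e^{-\lambda}. \qquad ∎$$

### 5.4 End of the proof

**Proof of (4).** The case $j=1$ is covered by enlarging $C$. For $j\ge2$, consider the $\lambda$ segments
$$\{(4ls+i,0,0):0\le i<s\},\qquad0\le l<\lambda,$$
which lie in $B(4r)$. By Lemma 5 with $u=s$ and $h=1$, and the Paley–Zygmund inequality, each segment contains at least $s\pi(s)/2$ long vertices with probability at least $c$. These events depend on disjoint sets of edges. So, except with probability $e^{-c\lambda}$, the union of the segments contains at least $s\pi(s)/2$ long vertices.

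Call a vertex of this union *bad* if it is long and its set $Z_j$ misses $K_1$ or $K_2$. By Lemma 7, the expected number of bad vertices is at most $4\lambda s\pi(s)e^{-c\lambda}$. By Markov's inequality, there are fewer than $s\pi(s)/2$ of them, except with probability $8\lambda e^{-c\lambda}$.

Outside these two exceptional events, some vertex has a set $Z_j$ that meets both $K_1$ and $K_2$. By (18), $T(K_1,K_2)\le2jw_r$. Since $\lambda\ge j^{1/5}/2$, this proves (4).

**Proof of (5).** We first need a rough bound. If $\mathbb EY<\infty$, then $\mathbb P(t_e>t)=\mathbb P(Y>t)^{1/6}\le Ct^{-1/6}$. Let $\Theta$ be the fiftieth largest weight in $\Lambda$, counted with multiplicity. Then
$$\mathbb P(\Theta>t)\le(Cr^3t^{-1/6})^{50},$$
and $\mathbb E\Theta^8\le Cr^{150}$ because $50/6>8$.

We claim that edges of $\Lambda$ of weight at most $\Theta$ join $K_1$ to $K_2$. Suppose not, and let $Q$ be the set of vertices that such edges join to $K_1\cap\Lambda$. By (a), both $Q$ and $\Lambda\setminus Q$ have at least $r$ vertices. The edge-isoperimetric inequality in a cube [4] gives at least
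$$\min(\#Q,\ \#(\Lambda\setminus Q))^{2/3}\ge r^{2/3}$$
edges between them. All these edges have weight greater than $\Theta$, which is impossible once $r^{2/3}\ge50$.

It follows that $X=T(K_1,K_2)$ satisfies $X\le Cr^3\Theta$, so $\|X\|_8\le Cr^{22}$. Let $J=\lfloor r^\delta\rfloor$. By (4) and Hölder's inequality,
$$\|X\|_4\le\|X\wedge2Jw_r\|_4+\|X\|_8\,\mathbb P(X>2Jw_r)^{1/8}\le Cw_r+Cr^{22}\exp(-cr^{\delta/5}).$$
This gives (5) and completes the proof of Proposition 1. ∎

## 6 Discussion

**The near-critical window.** We never locate the critical window at scale $r$. Our upper bounds use labels up to $p_c+r^{-\delta}$, and our lower bounds use labels above $p_c+r^{-4}$. This gap is harmless because rescaling the index of a monotone sequence changes its partial sums only by a bounded factor, as in (6).

**Other dimensions.** The condition $\alpha<1$ in (1) is essential to Lemma 5. It ensures that large critical clusters hit any given path. Our method therefore does not extend to high dimensions, where the one-arm probability decays like $R^{-2}$.

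**Limiting constants and geodesics.** For weights in $\{0,1\}$, we do not prove that $\mathbb ET(R)/\log R$ or $\operatorname{Var}T(R)/\log R$ converges. This seems to require convergence in law of the annulus times, which Theorem A does not provide. When $A_\infty=\infty$, Item 1 implies that the infimum defining $T(0,x)$ is attained. We do not address the existence of minimizing paths when $A_\infty<\infty$.

## References

[1] M. Aizenman and D. J. Barsky. Sharpness of the phase transition in percolation models. *Comm. Math. Phys.* 108 (1987).

[2] A. Auffinger, M. Damron and J. Hanson. *50 Years of First-Passage Percolation.* American Mathematical Society, 2017.

[3] P. Billingsley. *Convergence of Probability Measures*, second edition. Wiley, 1999.

[4] B. Bollobás and I. Leader. Edge-isoperimetric inequalities in the grid. *Combinatorica* 11 (1991).

[5] J. T. Chayes, L. Chayes and R. Durrett. Critical behavior of the two-dimensional first passage time. *J. Stat. Phys.* 45 (1986).

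[6] L. Chayes. On the critical behavior of the first passage time in $d\ge3$. *Helv. Phys. Acta* 64 (1991).

[7] J. T. Cox and R. Durrett. Some limit theorems for percolation processes with necessary and sufficient conditions. *Ann. Probab.* 9 (1981).

[8] M. Damron, W.-K. Lam and X. Wang. Asymptotics for 2D critical first passage percolation. *Ann. Probab.* 45 (2017).

[9] H. Duminil-Copin and V. Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. *Comm. Math. Phys.* 343 (2016).

[10] Y. Feng. Polynomial decay of the one-arm probability for critical percolation in dimensions three and higher. arXiv:2612.24674.

[11] G. R. Grimmett and J. M. Marstrand. The supercritical phase of percolation is well behaved. *Proc. Roy. Soc. London Ser. A* 430 (1990).

[12] H. Guo, X. Li and Y. Zeng. Quasi-multiplicativity and scaling relations in three-dimensional critical percolation. arXiv:2612.50439.

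[13] H. Kesten. Aspects of first passage percolation. In *École d'Été de Probabilités de Saint-Flour XIV*, Lecture Notes in Math. 1180. Springer, 1986.

[14] H. Kesten and Y. Zhang. A central limit theorem for "critical" first-passage percolation in two dimensions. *Probab. Theory Related Fields* 107 (1997).

[15] G. Kozma and S. Nitzan. A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality. arXiv:2401.12397.

[16] J.-F. Le Gall. Propriétés d'intersection des marches aléatoires, I. *Comm. Math. Phys.* 104 (1986).

[17] C. M. Newman and M. S. T. Piza. Divergence of shape fluctuations in two dimensions. *Ann. Probab.* 23 (1995).

[18] J. Wehr and M. Aizenman. Fluctuations of extensive functions of quenched random couplings. *J. Stat. Phys.* 60 (1990).

[19] Y. Zhang. Double behavior of critical first-passage percolation. In *Perplexing Problems in Probability.* Birkhäuser, 1999.
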